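# The sharp threshold of PhaseLift

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the exact oversampling ratio at which PhaseLift recovers a signal from Gaussian phaseless measurements. The result covers real and complex data and positive semidefinite matrices of any fixed rank, with or without trace minimization. The threshold is the value of an explicit Gaussian variational problem. For real phase retrieval it lies between 3.10 and 3.48, which refutes the published value 3. For complex phase retrieval it lies between 6.01 and 6.35. Trace minimization always lowers the threshold strictly.

## 1. Introduction

Let $\mathbb K\in\{\mathbb R,\mathbb C\}$ and fix $r\ge1$. Put $d=r$ if $\mathbb K=\mathbb R$ and $d=2r$ if $\mathbb K=\mathbb C$. Let $A\in\mathbb K^{m\times n}$ have independent standard Gaussian entries, and let $\mathcal A(X)=\operatorname{diag}(AXA^*)\in\mathbb R^m$. Given a deterministic $X_0\succeq0$ of rank $r$, consider the programs

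$$
\begin{aligned}
(\mathrm{tr})&\qquad \text{minimize }\operatorname{tr}X\ \text{ subject to }X\succeq0,\ \mathcal A(X)=\mathcal A(X_0),\\
(\mathrm{feas})&\qquad \text{find }X\succeq0\ \text{ with }\mathcal A(X)=\mathcal A(X_0).
\end{aligned}
$$

A program *succeeds* if $X_0$ is its only solution. For $r=1$, (tr) is PhaseLift. We ask for the critical value of $m/n$.

### Previous results

Candès, Strohmer and Voroninski [5] proved that PhaseLift succeeds when $m\ge Cn\log n$. Demanet and Hand [6] proved the same for (feas). Candès and Li [4] reduced the requirement to $m\ge Cn$. For rank $r$, $m\ge Crn$ suffices for (tr) [8]. None of these results identifies the constant.

Two sharp constants have been claimed in the real case.

- Abbasi, Salehi and Hassibi [1] state that the threshold of (tr) is $3r$. They use a universality argument that replaces the rank-one measurement matrices by shifted Wigner matrices.
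- Sarao Mannelli, Vanden-Eijnden and Zdeborová [9] state, for $r=1$, that (feas) fails when $m/n\le2$ and succeeds with positive limiting probability when $m/n>2$.

These claims conflict, since success of (feas) implies success of (tr). Our results show that the sufficiency part of each is false for $r=1$. When $m\asymp n$, a weighted sum of the measurement matrices has a free compound Poisson spectrum rather than a semicircular one, and this changes the threshold. The recent sharp results on ellipsoid fitting [10] concern the different regime $m\asymp n^2$.

### New results

Let $y,g$ be independent $N(0,I_d/d)$ vectors in $\mathbb R^d$. For $\bullet\in\{\mathrm{tr},\mathrm{feas}\}$ define

$$
\boxed{\ \frac1{\alpha_\bullet}=\delta_\bullet=\inf_{u,\beta,\sigma}\ \max\Big\{\mathbb E\big(1-\sqrt{u\cdot y}\big)^2,\ \ \sigma^{-2}\,\mathbb E|u-\beta y-\sigma g|^2\Big\}.\ }\tag{1}
$$

Here $\sigma>0$, and $u=u(y,g)\in\mathbb R^d$ is square integrable with $u\cdot y\ge0$. We take $\beta=1$ for (tr) and allow any $\beta\in\mathbb R$ for (feas). Section 2 reduces (1) to three scalar equations for (tr) and four for (feas).

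We write "whp" for "with probability tending to one".

**Theorem 1.** Let $n\to\infty$ with $m/n\to\alpha$.

(a) If $\alpha>\alpha_\bullet$, then $(\bullet)$ succeeds whp. Moreover, there is a constant $C$ such that whp every $X\succeq0$ (with $\operatorname{tr}X\le\operatorname{tr}X_0$ if $\bullet=\mathrm{tr}$) satisfies
$$\|X-X_0\|_F\le \frac Cm\sum_i|\mathcal A(X-X_0)_i|.$$

(b) If $\alpha<\alpha_\bullet$, then $(\bullet)$ fails whp. For (tr), whp $X_0$ is not even a minimizer.

**Theorem 2.** For every $d$ we have $2d<\alpha_{\rm tr}<\alpha_{\rm feas}<\infty$. Both thresholds are $(3+o(1))d$ as $d\to\infty$. Furthermore,

$$3.10<\alpha_{\rm tr}<\alpha_{\rm feas}<3.48\quad(d=1),\qquad 6.01<\alpha_{\rm tr}<\alpha_{\rm feas}<6.35\quad(d=2).$$

Formula (1) is exact. The numerical brackets come from simple test functions and are not optimized.

### Method

We start from the idea of Demanet and Hand [6]. The positive semidefinite cone is so sharp at $X_0$ that recovery follows from an *inexact dual certificate*: a matrix that is small on the tangent space and positive definite on its complement. Because the certificate may be inexact, a bounded number of Gaussian conditioning steps suffices to build it arbitrarily close to the threshold. Below the threshold, the same conditioning produces an approximate feasible direction that rules out every certificate.

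The conditioning and the fixed-point iteration adapt Bolthausen's method [3]. The form of (1) was suggested by Gordon's min–max comparison, which the proofs do not use.

**Notation.** We write $|\cdot|$ for Euclidean and Frobenius norms, $\|\cdot\|$ for the operator norm, and $\|\cdot\|_*$ for the nuclear norm. For random variables, $\|\cdot\|_s$ is the $L^s$ norm. For an array $x$ with $m$ rows, $\langle x\rangle=m^{-1}\sum_i x_i$ and $\|x\|_s=\langle|x|^s\rangle^{1/s}$.

## 2. The variational problem

Fix $\bullet$ and write $\delta=\delta_\bullet$. Set
$$\rho=|y|,\qquad p=\rho^2,\qquad q=y\cdot g,\qquad \gamma=\sqrt d\,q/\rho,\qquad L(u)=\mathbb E(1-\sqrt{u\cdot y})^2 .$$
The variable $\gamma$ is standard normal and independent of $y$. The functional $L$ is convex and $L^2$-continuous on the cone $\{u\cdot y\ge0\}$. Put
$$M_s=\mathbb E\rho^s=(2/d)^{s/2}\,\Gamma\big(\tfrac{d+s}2\big)/\Gamma\big(\tfrac d2\big).$$
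Replacing $d$ by $d+2$ multiplies $M_1^2$ by $1+\frac1{d(d+2)}$, and $M_1\to1$ as $d\to\infty$. Telescoping gives $M_1>e^{-1/(4d)}$. Hence $L(y)=2-2M_1<1/(2d)$.

**Proposition 3.** The infimum (1) is attained, and $0<\delta<1/(2d)$. For any minimizer put
$$t=\sqrt{u\cdot y},\qquad \lambda=1/t-1,\qquad e=(u-\beta y-\sigma g)/\sigma,\qquad\kappa=-\mathbb E\lambda p .$$
Then $t>0$, and there is $\tau>0$ such that, with $b=\beta-\tau$,

$$e=(\tau/\sigma)\lambda y,\qquad t^2-\tau p/t=bp+\sigma q,\tag{2}$$

$$\mathbb E(1-t)^2=\mathbb E|e|^2=-\mathbb E\,e\cdot g=\kappa+\mathbb E(1-t)=\delta.\tag{3}$$

We have $\kappa>0$ for (tr) and $\kappa=0$ for (feas). In both cases $\mathbb Et^2\le\beta\le1$, and $t$ and $e$ have all moments.

*Proof.* Let $\beta_0$ minimize $L(\beta y)$ over admissible $\beta\ge0$, so $\beta_0=1$ or $M_1^2$. Put $\delta_0=L(\beta_0y)<1/(2d)$. Let
$$v_0=\big(1/(\sqrt{\beta_0}\rho)-1\big)y,\qquad S=\{\varepsilon\le\rho\le1/\varepsilon,\ |g|\le1/\varepsilon\},$$
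and consider, for small $\sigma$,

$$u=\beta_0y+\sigma(g+\varepsilon v_0)1_S.\tag{4}$$

The second term in (1) does not depend on $\sigma$ and tends to $0$ with $\varepsilon$. The derivative of $L(u)$ at $\sigma=0$ is $-\varepsilon\|v_01_S\|_2^2<0$. Hence $\delta<\delta_0$.

Take a minimizing sequence $u=\beta y+\sigma(g+e)$. Eventually $\|e\|_2^2\le1/(2d)$ and $\mathbb E\,u\cdot y\le4$. Suppose $|(\beta,\sigma)|\to\infty$ along a subsequence. Dividing by this norm and taking a weak limit gives $(\beta',\sigma')\ne0$ and $e'$ such that $(\beta'y+\sigma'(g+e'))\cdot y$ is nonnegative with mean zero. It therefore vanishes. Multiplying by $\gamma/\rho$ and taking expectations forces $\sigma'=0$, since $\|e'\|_2<d^{-1/2}$. Then $\beta'=0$, a contradiction.

So the sequence is bounded, and weak lower semicontinuity gives a minimizer. It has $\sigma>0$ because $\delta<\delta_0$. Also $\delta>0$, since otherwise $\beta p+\sigma q\equiv1$.

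Now consider the convex program in $(u,\beta,\sigma)$

$$\text{minimize }L(u)\quad\text{subject to}\quad\|u-\beta y-\sigma g\|_2\le\sqrt\delta\,\sigma.\tag{5}$$

By (4) it has a strictly feasible point. Its value is $\delta$: a feasible point with $L<\delta$, mixed with a strictly feasible point, would contradict (1). So every minimizer of (1) solves (5), and a Lagrange multiplier exists. The multiplier is positive because the unconstrained infimum of $L$ is $0$. Write it as $\sqrt\delta\sigma/\tau$.

The constraint is active, so $\mathbb E|e|^2=\delta$. Stationarity in $\sigma$ gives $\mathbb E\,e\cdot g=-\delta$. Optimality in $u$ says that $u$ minimizes
$$(1-\sqrt{u\cdot y})^2+|u-\beta y-\sigma g|^2/(2\tau)$$
pointwise. The square root has infinite slope at $0$, so $t>0$ and (2) follows. For (feas), stationarity in $\beta$ gives $\kappa=0$.

By (2), $s=t/\sqrt\rho$ solves $s^2-\tau\sqrt\rho/s=b\rho+\sigma\gamma/\sqrt d$. Thus $s^2\le1+\tau\sqrt\rho+|b|\rho+\sigma|g|$. It follows that $t$ and $\sigma|e|=|s^2-\beta\rho-\sigma\gamma/\sqrt d|$ have all moments.

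In both cases $\beta\kappa=\kappa$. The identity $\mathbb E\,e\cdot(g+e)=0$ reads $\mathbb E\lambda(t^2-\beta p)=0$, that is, $\mathbb Et^2=\mathbb Et+\kappa$. This gives the last equality in (3). Taking expectations in (2) gives $\mathbb Et^2=\beta-\tau\kappa$. Hence $\delta=(\tau+2)\kappa$ for (tr), and $\beta=1-\delta$ for (feas). ∎

Equation (2) determines $t$ as a smooth function of $(y,g)$ for $y\neq0$. Put
$$J=2t+\tau p/t^2,\qquad \omega=\frac{\tau p}{2t^3+\tau p}\in(0,1).$$
Implicit differentiation and Gaussian integration by parts give

$$\nabla_gt=\sigma y/J,\qquad\nabla_ge=-\omega\,yy^{\mathsf T}/p,\qquad\mathbb E\omega=d\delta.\tag{6}$$

Thus $(\sigma,\tau,\delta)$ solves the scalar system
$$\mathbb E(1-t)^2=\delta,\qquad\tau^2\,\mathbb E\lambda^2p=\sigma^2\delta,\qquad\mathbb E\omega=d\delta.$$
For (feas) there is the extra unknown $\beta$ and the extra equation $\mathbb E\lambda p=0$.

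Conversely, any solution with $\sigma,\tau>0$ and value $\hat\delta$ has $\hat\delta=\delta$. Indeed, $\hat\delta\ge\delta$ by (1). The solution also satisfies the optimality conditions of (5) with $\hat\delta$ in place of $\delta$. The minimizer of (1) is feasible for that program, so $\hat\delta\le\delta$.

### Proof of Theorem 2

Clearly $\delta_{\rm feas}\le\delta_{\rm tr}$. If equality held, a minimizer for (tr) would also be one for (feas), giving both $\kappa>0$ and $\kappa=0$. With Proposition 3, this proves the first assertion.

*Upper bounds on $\delta_{\rm tr}$.* Take $s=a_0+a_1\sqrt\rho+a_2\gamma$, $\sigma=\sqrt d\,a_3$ and $u=s^2y/\rho+\sigma(g-qy/p)$. The two terms in (1) are at most

$$U_1=1-2a_0M_{1/2}+(a_0^2+a_2^2-2a_1)M_1+2a_0a_1M_{3/2}+a_1^2,$$

$$U_2=\frac{\mathbb E\big(a_0^2+a_2^2+2a_0a_1\sqrt\rho-(1-a_1^2)\rho\big)^2+\mathbb E\big(2a_2(a_0+a_1\sqrt\rho)-a_3\big)^2+2a_2^4}{d\,a_3^2}.$$

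*Lower bounds on $\delta_{\rm feas}$.* For $c>0$ put $t'=M_{4/3}\,\rho^{2/3}\exp(c\gamma+c^2/2)$ and $\lambda'=1/t'-1$, so that $\mathbb E\lambda'p=0$. We have
$$(1-t)^2-(1-t')+\lambda't^2=(t-t')^2/t'\ge0 .$$
Since $t^2=\beta p+\sigma y\cdot(g+e)$, it follows that
$$\delta\ge1-\mathbb Et'+\sigma\big(-\mathbb E\lambda'q-\sqrt\delta\,\|\lambda'y\|_2\big).$$
Considering the two possible signs of the bracket gives

$$\delta\ge\min\left\{1-M_{2/3}M_{4/3}\exp(c^2),\ \ \frac{c^2M_{1/3}^2}{d\,\big(M_{2/3}\exp(c^2)-M_{4/3}^2\big)}\right\}.\tag{7}$$

Besides $M_2=1$, the required moments are, to five decimals:

| | $M_{1/3}$ | $M_{1/2}$ | $M_{2/3}$ | $M_1$ | $M_{4/3}$ | $M_{3/2}$ |
|---|---|---|---|---|---|---|
| $d=1$ | .85754 | .82218 | .80238 | .79788 | .83086 | .86004 |
| $d=2$ | .92772 | .90640 | .89298 | .88623 | .90275 | .91906 |

The following choices give the stated brackets:

| | $(a_0,a_1,a_2,a_3)$ | $\max(U_1,U_2)$ | $c^2$ | right side of (7) |
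|---|---|---|---|---|
| $d=1$ | $(.5,\,.5,\,.28,\,.75)$ | $<.3221$ | $.065$ | $>.2879$ |
| $d=2$ | $(.57,\,.425,\,.21,\,.6)$ | $<.16637$ | $.043$ | $>.1577$ |

Finally, $M_s=1+s(s-2)/(4d)+O(d^{-2})$. Take $(a_0,a_1,a_2,a_3)=(\frac23,\frac13,\frac1{3\sqrt d},\frac1{\sqrt d})$ and $c^2=\frac1{9d}$. Then $U_1$, $U_2$ and both terms in (7) equal $(1+o(1))/(3d)$. ∎

## 3. The key inequality

The next inequality will exclude negative outlying eigenvalues of the certificate.

**Proposition 4.** There is $\nu\in\mathbb R$ such that
$$\Xi(\nu):=\mathbb E\big[t\,(|g-\nu y|^2-1-\nu^2)\big]<\delta\nu^2 .$$

*Proof.* **Case 1: $\tau\le3\beta/4$.** Here $b>0$ and $\tau\le3b$. For $s>0$ put
$$\theta_s=b+\tau/s,\qquad\psi_s=\tfrac12\arctan(\sigma/\theta_s)\in(0,\pi/4).$$
Rotate to the independent Gaussian vectors $x_1=y\cos\psi_s+g\sin\psi_s$ and $x_2=g\cos\psi_s-y\sin\psi_s$. By (2),
$$\{t>s\}=\{\theta_sp+\sigma q>s^2\}=\{c_1|x_1|^2-c_2|x_2|^2>s^2\}$$
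for some $c_1,c_2>0$. Let $m_j=\mathbb E[1_{t>s}(|x_j|^2-1)]$. The indicator decreases in $|x_2|$, so $m_2\le0$.

Put
$$z=g\cos\psi_1-y\sin\psi_1=x_1\sin(\psi_s-\psi_1)+x_2\cos(\psi_s-\psi_1).$$
The cross term vanishes by the symmetry $x_2\mapsto-x_2$, and $|\psi_s-\psi_1|<\pi/4$. Therefore
$$\mathbb E[1_{t>s}(|z|^2-1)]\le(m_1+m_2)\sin^2(\psi_s-\psi_1).$$

Integrate over $s$, and let $H(t)=\int_0^t\sin^2(\psi_s-\psi_1)\,ds$. By (2), $(y\cdot\nabla_y+g\cdot\nabla_g)t=2t^2/J\le t$. Radial integration by parts in $\mathbb R^{2d}$ gives
$$\mathbb E[t(|z|^2-1)]\le\mathbb E[H(t)(|y|^2+|g|^2-2)]\le d^{-1}\,\mathbb E[t\sin^2(\psi_t-\psi_1)].$$

Concavity of $\arctan$ on $[0,\infty)$ gives
$$|\psi_t-\psi_1|\le|1-\beta/\theta_t|\,\psi_1=\frac{\tau|1-t|}{bt+\tau}\,\psi_1 .$$
Also $t\tau^2/(bt+\tau)^2\le\tau/(4b)\le3/4$ and $\psi_1^2\le(\pi^2/8)\sin^2\psi_1$. Hence
$$\mathbb E[t(|z|^2-1)]\le\tfrac{3\pi^2}{32}\,\delta\sin^2\psi_1<\delta\sin^2\psi_1 .$$
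Take $\nu=\tan\psi_1$.

**Case 2: $\tau>3\beta/4$.** Let $G=\mathbb E[p/J]$. Differentiating (6) gives
$$\Delta_gt=\frac{\sigma^2}{2\tau}\,\omega(1-\omega)(3\omega-1)\le\frac{\sigma^2\omega}{6\tau}.$$
Gaussian integration by parts yields
$$\mathbb E[t(|g|^2-1)]=d^{-2}\,\mathbb E\Delta_gt\le\frac{\sigma^2\delta}{6\tau d},\qquad\mathbb E[tq]=\frac{\sigma G}d .$$
By Cauchy–Schwarz,
$$\mathbb E[t(p-1)]-\delta\le\sqrt{2\delta/d}-\delta\le\frac1{2d}.$$
For $\nu=2\sigma G$ we obtain $\Xi(\nu)-\delta\nu^2\le\frac{\sigma^2}{d}\big(\frac\delta{6\tau}-2G^2\big)$.

We have $\mathbb E[p/t]=1-\kappa\le1$, and so $\mathbb E[tJ]\le2\beta+\tau$. Hölder's inequality gives $M_{4/3}^3\le G\cdot\mathbb E[tJ]\cdot\mathbb E[p/t]$. It therefore suffices to prove

$$12\,M_{4/3}^6\,\frac\tau{(2\beta+\tau)^2}>\delta.\tag{8}$$

*Suppose $d\ge2$.* Then $p$ is an average, over pairs of coordinates, of standard exponential variables. Jensen's inequality gives $M_{4/3}\ge\Gamma(5/3)>0.9$ and $M_{-4/3}\le\Gamma(1/3)<2.68$. By AM–GM, $1-\omega\le\frac23t(\tau p)^{-1/3}$. Since $\mathbb E\omega<\frac12$ and $\mathbb Et^2\le1$, Cauchy–Schwarz gives $\frac12<\frac23\tau^{-1/3}\sqrt{2.68}$. Thus $\tau<11$.

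The function $\tau/(2\beta+\tau)^2$ is unimodal in $\tau$. On $[3\beta/4,11]$ it is therefore at least $\min(12/121,\,11/169)$. The left side of (8) exceeds $0.4$, while $\delta<1/4$.

*Suppose $d=1$.* By Theorem 2, $\mathbb E\omega=\delta<1/3$. Put $x=(bp+\sigma q)/(\tau p)^{2/3}$. By (2), $\omega=\Omega(x)$, where the decreasing function $\Omega$ is determined by
$$x^3=\frac{(1-3\Omega)^3}{4\Omega^2(1-\Omega)} .$$
The denominator increases on $(0,2/3)$. So for $0<h<1/3$, $|x|$ is smaller at $\Omega=\frac13+h$ than at $\Omega=\frac13-h$. Consequently $\Omega(x)+\Omega(-x)\ge2/3$.

If $b\le0$, the symmetry of $q$ given $p$ would then give $\mathbb E\omega\ge1/3$. Hence $b>0$, so $3\beta/4<\tau<\beta$. The left side of (8) is at least $12\,(0.83)^6\,(12/121)>0.38>\delta$. ∎

## 4. Tools for Gaussian matrices

In this section $W$ is an $m\times N$ standard Gaussian matrix over $\mathbb K$, and $N/m\to\delta'\in(0,1)$.

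### 4.1 Revealing a Gaussian matrix

A *scheme* consists of:

- a side variable $\zeta$;
- finitely many independent standard $\mathbb K$-Gaussians $\xi_1,\xi_2,\dots$, independent of $\zeta$;
- equally many orthonormal $\mathbb K$-valued functions $\phi_j=\phi_j(\zeta,\xi_1,\dots,\xi_{j-1})$ with all moments.

Let $\Phi$ be the span of the $\phi_j$, and let $U$ be the linear isometry $\phi_j\mapsto\xi_j$. By Gram–Schmidt, a scheme can be extended so that $\Phi$ contains any given function of the existing variables that has all moments. Schemes never depend on $m$. Given $m$ independent copies of $(\zeta,\xi_1,\xi_2,\dots)$, we write $[h]$ for the array of the $m$ values of a function $h$.

**Lemma 5.** Fix a scheme, and let $W$ be independent of $m$ independent copies of $\zeta$. On an enlarged probability space, these extend to independent copies of $(\zeta,\xi_1,\xi_2,\dots)$, and there are a random isometry $k:\Phi\to\mathbb K^N$ and a standard Gaussian matrix $\widetilde W$, independent of $k$ and of the copies, with the following properties. For each $\phi\in\Phi$,

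$$\|Wk(\phi)-[U\phi+\sqrt{\delta'}\phi]\|_4\to0\quad\text{in probability}.\tag{9}$$

Moreover, if $\Pi$ is the projection onto the span of the $[\phi_j]$, then whp

$$Wk'=(I-\Pi)\widetilde Wk'\quad\text{for all }k'\perp k(\Phi).\tag{10}$$

*Proof.* We construct orthonormal vectors $f_j\in\mathbb K^m$ and $k_j\in\mathbb K^N$. Let $\Pi_j$ and $\Pi_j'$ project onto the spans of the first $j$ of each. We maintain the property that, given all revealed variables, $W_j=(I-\Pi_j)W(I-\Pi_j')$ is a standard Gaussian map between the two orthogonal complements.

At step $j$ the vector $[\phi_j]$ is known. Obtain $f_j$ from it by Gram–Schmidt. This is possible whp; otherwise choose $f_j$ arbitrarily. Reveal $W_{j-1}^*f_j=\chi_jk_j$ with $|k_j|=1$ and $\chi_j>0$. Then $\chi_j^2/m\to\delta'$.

The matrix $(I-\Pi_j)W_{j-1}$ is conditionally independent of this vector. Its value at $k_j$ can therefore be written as $(I-\Pi_j)[\xi_j]$, where $[\xi_j]$ is a standard Gaussian vector independent of the past. Here the missing $j$ coordinates are filled with fresh Gaussians. The Gaussian property passes to $W_j$, and
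$$W_{j-1}=\big(\chi_jf_j+(I-\Pi_j)[\xi_j]\big)k_j^*+W_j .$$

Sum over $j$, set $k(\phi_j)=k_j$, and complete the last $W_j$ to $\widetilde W$ with fresh Gaussians. This proves (10). By the law of large numbers, $\sqrt mf_j-[\phi_j]$ and $\Pi_j[\xi_j]$ are combinations of $[\phi_1],\dots,[\phi_j]$ with coefficients tending to zero. This proves (9). ∎

From now on we identify $\mathbb R^d$ with row vectors in $\mathbb K^r$. If $V,V'$ have a jointly $O(d)$-invariant law, then $\mathbb EV^*V'=r^{-1}\,\mathbb E[V\cdot V']\,I_r$. The maps $U$ and $k$ act entrywise on rows.

**Lemma 6.** Let $F(y,g)\in\mathbb R^d$ be $O(d)$-equivariant and Lipschitz in $g$, with all moments and $\|F\|_2=1$. Put $\ell_F=d^{-1}\mathbb E|\nabla_gF|^2$, and let $0<\vartheta<1$ satisfy $\vartheta^2\ell_F<1$. Let $\zeta=(y,g^0)$ have the law of $(y,g)$.

For each $\varepsilon>0$ there are a scheme and $f\in\Phi^r$ with $\mathbb Ef^*f=I_r/r$ such that
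$$g:=\vartheta\,Uf+\sqrt{1-\vartheta^2}\,g^0\qquad\text{satisfies}\qquad\|F(y,g)-f\|_2\le\varepsilon .$$
The pair $(y,g)$ has its original law.

*Proof.* Starting from $g^0$, define
$$f^l=F(y,g^l),\qquad g^{l+1}=\vartheta\,Uf^l+\sqrt{1-\vartheta^2}\,g^0,$$
extending the scheme at each step so that $f^l\in\Phi^r$. By induction, the $g^l$ are jointly Gaussian and independent of $y$, each has law $N(0,I_d/d)$, and their cross-covariances are real multiples of $I_d$. Indeed, equivariance transfers the last property to the $f^l$, and $U$ preserves it.

Let $w_j$ be the squared norm of the degree-$j$ Hermite component of $F$ in $g$. Then $\sum jw_j=\ell_F$. For two such Gaussian vectors $g,g'$ with correlation $c$,
$$\|F(y,g)-F(y,g')\|_2^2=2\sum_jw_j(1-c^j)\le2(1-c)\ell_F=\ell_F\|g-g'\|_2^2 .$$
Hence $\|f^{l+1}-f^l\|_2^2\le\vartheta^2\ell_F\|f^l-f^{l-1}\|_2^2$ for $l\ge1$. Take $f=f^l$ with $l$ large. ∎

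### 4.2 A lower bound for weighted Gram matrices

We use the following consequence of the spectrum inclusion theorems of Belinschi–Capitaine [2, Theorem 1.1] for the GUE and Fan–Sun–Wang [7, Section 4] for the GOE.

> Let $\mathbf G$ be an $n'\times n'$ GUE or GOE matrix with off-diagonal variance $1/n'$. Let $\mathbf H$ be a fixed number of deterministic matrices of bounded norm, and let $P$ be a fixed self-adjoint $*$-polynomial. Let $\mathsf s$ be a standard semicircular element free from $(M_{n'},\operatorname{tr}/n')$. If $P(\mathsf s,\mathbf H)\succeq-o(1)$, then for each $\varepsilon>0$, whp $P(\mathbf G,\mathbf H)\succeq-\varepsilon$.

**Lemma 7.** Fix $\Theta>1$. Let $t_i\in[1/\Theta,\Theta]$, $\Lambda=\operatorname{diag}(1/t_i-1)$ and $D=\operatorname{diag}(1-t_i)$. Let $\Pi$ be a projection of bounded rank. Let $B,E$ have $m$ rows, a fixed number of columns and norm $O(\sqrt m)$, with $\Pi E=E$. Suppose all these are independent of $W$.

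For each $\varepsilon>0$, whp every vector $z=Ba+Ea+(I-\Pi)Wk$ satisfies
$$\frac{z^*\Lambda z}m\ge\frac{(Ba)^*D(Ba)-|Ea|^2}m+\frac{\operatorname{tr}D-N}m|k|^2-\varepsilon(|a|^2+|k|^2).$$

*Proof.* Condition on everything except $W$. Embed the spaces of $z$, $k$ and $a$ as orthogonal coordinate blocks of $\mathbb K^{n'}$, where $n'$ is the sum of their dimensions. Let $P_1,P_2$ project onto the first two blocks. Then $W/\sqrt m=cP_1\mathbf GP_2$ with $c^2=n'/m$. By the quoted theorem, it suffices to prove the operator inequality with $\mathsf s$ in place of $\mathbf G$, up to $o(1)$.

Use the standard Fock model $\bigoplus_{j\ge1}L^2(M_{n'})^{\otimes j}$, with matrices acting on the first factor and $\ell\eta=1\otimes\eta$. There $\mathsf s=\ell+\ell^*$ is semicircular and free from $M_{n'}$, and $\ell^*H\ell=\operatorname{tr}H/n'$ for every matrix $H$. Put
$$Q=P_1-\Pi,\qquad \mathsf x=B/\sqrt m+cQ\ell P_2,\qquad\mathsf e=E/\sqrt m+cQ\ell^*P_2 .$$
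Since $(I+\Lambda)D=\Lambda$,
$$(\mathsf x+\mathsf e)^*\Lambda(\mathsf x+\mathsf e)-\mathsf x^*D\mathsf x+\mathsf e^*\mathsf e=(\mathsf e+D\mathsf x)^*(I+\Lambda)(\mathsf e+D\mathsf x)\succeq0 .$$
Because $QE=0$ and $\|P_2\ell\|^2=N/n'$, we have $\mathsf e^*\mathsf e\preceq(E^*E+NP_2)/m$. The matrix $B^*DQ/\sqrt m$ has bounded rank and norm, so $\|B^*DQ\ell\|/\sqrt m=O(m^{-1/2})$. Hence
$$\mathsf x^*D\mathsf x=\big(B^*DB+(\operatorname{tr}D)P_2\big)/m+o(1).$$
Combining these three facts proves the lemma. ∎

### 4.3 Delocalization

Part (a) below is the usual argument for Kashin-type subspaces.

**Lemma 8.** There are $C,\varepsilon_0>0$, depending only on $\delta'$, such that whp:

(a) if $v\in\mathbb K^{m\times r}$, $W^*v=0$ and $|S|\le\varepsilon_0m$, then $\|v\|_2\le C\|v1_{S^c}\|_2$;

(b) for all $x\in\mathbb R^m$, the matrix $B=W^*\operatorname{diag}(x)W/m$ satisfies $\|x\|_1\le C\|B\|_*/N+o(1)\|x\|_2$.

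*Proof.* (a) Whp $\|W\|\le3\sqrt m$. For small $\varepsilon_0$, the standard Gaussian singular value bound and a union bound show that whp every submatrix of at most $\varepsilon_0m$ rows has least singular value at least $\sqrt N/2$. Apply both bounds to $W^*(v1_S)=-W^*(v1_{S^c})$.

(b) Let $w_i^*$ be the rows of $W$. Put $\hat w_i=w_i/|w_i|$ and $x_i'=x_i|w_i|^2/N$. Whp all $|w_i|^2/N$ lie in $[1/2,2]$. Let $K_{ij}=N|\hat w_i^*\hat w_j|^2-1$ for $i\ne j$, and $K_{ii}=0$. Then
$$\hat w_j^*B\hat w_j=\frac{N-1}m\,x_j'+\frac{\operatorname{tr}B}N+\frac{(Kx')_j}m .$$
Also $\sum_j|\hat w_j^*B\hat w_j|\le\|\sum_j\hat w_j\hat w_j^*\|\,\|B\|_*\le C\|B\|_*$. It remains to show $\|K\|=o(m)$.

The entries of $K$ have bounded fourth moments. For distinct indices, the fourth moments of the sphere give $\mathbb E[K_{ij}K_{jl}\mid\hat w_i,\hat w_l]=c_NK_{il}$, with $c_N=2/(N+2)$ over $\mathbb R$ and $1/(N+1)$ over $\mathbb C$. Thus $\mathbb E\operatorname{tr}K^4=O(m^3+m^4c_N^2)=O(m^3)$, which suffices. ∎

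## 5. Recovery above the threshold

By invariance, assume that the range of $X_0$ is spanned by the first $r$ coordinate vectors. The first $r$ columns of $A$ are then $\sqrt r\,[y]$. For Hermitian $H$, let $H_\perp$ be its lower-right $(n-r)\times(n-r)$ block, and let $H_T=H-H_\perp$. Put $T=\{H:H_\perp=0\}$.

In this section $W$ denotes the last $N=n-r$ columns of $A$. Since we may discard rows, it suffices to treat $n/m\to\delta'<\delta$ with $\delta'$ arbitrarily close to $\delta$. Put $\vartheta=\sqrt{\delta'/\delta}$.

**Step 1: the choice of $\delta'$.** Take $\nu$ from Proposition 4, and put $c=\tau/\sigma$ and $\mu=c-\nu$. Write $g=\vartheta g^\circ+\sqrt{1-\vartheta^2}g^0$ with $y,g^\circ,g^0$ independent and identically distributed. Define
$$Q_\vartheta=\kappa(1+\mu^2)+\mathbb E\big[(1-t)\,|\mu y+g^\circ+\vartheta e|^2\big].$$
This is continuous in $\vartheta$. At $\vartheta=1$ the vector inside is $z+cy/t$, where $z=g-\nu y$. By (2) and (3),
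$$
\begin{aligned}
\mathbb E(1-t)|z+cy/t|^2&=\mathbb E(1-t)|z|^2+2c\,\mathbb E\lambda\,y\cdot z+c^2\,\mathbb E(\lambda^2+\lambda)p\\
&=\mathbb E(1-t)|z|^2-\delta+2c\nu\kappa-c^2\kappa .
\end{aligned}
$$
Using $\kappa+\mathbb E(1-t)=\delta$, we obtain $Q_1=\delta\nu^2-\Xi(\nu)>0$. Fix $\delta'$ so close to $\delta$ that
$$c_1:=\min(Q_\vartheta,\ \delta-\delta')>0 .$$

**Step 2: the certificate.** Let $\varepsilon>0$ be small. Constants in $O(\varepsilon)$ below depend on neither $\varepsilon$ nor the scheme.

Let $\bar t$ be $t$ clipped to $[1/\Theta,\Theta]$, and put $\bar\lambda=1/\bar t-1$. Choose $\Theta$ so large that $\|\bar t-t\|_2\le\varepsilon$ and $\|(\bar\lambda-\lambda)y\|_2\le\varepsilon$.

For $F=e/\sqrt\delta$, (6) gives $\ell_F=\mathbb E\omega^2/(d\delta)\le1$. Apply Lemma 6 with accuracy $\varepsilon/\Theta$, taking the copies of $g^0$ independent of $A$. Then apply Lemma 5. Here $g^\circ=Uf$. Define
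$$Y=\kappa I+m^{-1}A^*\operatorname{diag}[\bar\lambda]\,A .$$

**Step 3: $|Y_T|=O(\varepsilon)$ whp.** The upper-left block of $Y$ tends to $(\kappa+\mathbb E\bar\lambda p)I_r=O(\varepsilon)$. The lower-left block is $\sqrt r\,W^*[\bar\lambda y]/m$. Since $\bar\lambda y=(\sqrt\delta/c)f+O(\varepsilon)$ in $L^2$ and $\|W\|=O(\sqrt m)$, it suffices to bound $W^*[f]/m$.

By (10), the columns of this matrix lie in $k(\Phi)$. By (9), its coordinate along $k(\phi_j)$ tends to
$$\mathbb E\big[\xi_j^*\,(f+\sqrt{\delta'}\,Uf)\big].$$
By (3) and equivariance, $F(y,g)+\sqrt\delta g$ is uncorrelated with $g$. It is then uncorrelated with each $\xi_j$, because $(g,\xi_j)$ is jointly Gaussian and independent of $y$. Since $\sqrt\delta\,\vartheta=\sqrt{\delta'}$, the displayed limit equals $\mathbb E[\xi_j^*(f-F)]$. Bessel's inequality gives $|W^*[f]/m|\le\varepsilon+o(1)$.

**Step 4: $Y_\perp\succeq(c_1-O(\varepsilon))I$ whp.** Write a unit vector $h\in\mathbb K^N$ as
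$$h=k(f\theta+\phi)+k',$$
where $\theta\in\mathbb K^r$, $\phi\in\Phi$ is orthogonal to the entries of $f$, and $k'\perp k(\Phi)$. Then $|\theta|^2/r+\|\phi\|_2^2+|k'|^2=1$.

Let $x=(\mu\theta/\sqrt r,\,h)\in\mathbb K^n$. By Lemma 5, uniformly in $h$,
$$Ax=\big[(\mu y+Uf+\sqrt{\delta'}f)\theta+U\phi\big]+\big[\sqrt{\delta'}\phi\big]+(I-\Pi)\widetilde Wk'+o(1)$$
in $\|\cdot\|_2$. Apply Lemma 7 to $\widetilde W$, with the two bracketed terms as $Ba$ and $Ea$, and use the law of large numbers.

In the resulting expectations, first replace $\sqrt{\delta'}f$ by $\vartheta e$. This costs $O(\Theta\cdot\varepsilon/\Theta)$. Then replace $\bar t$ by $t$, which costs $O(\varepsilon)$ by Cauchy–Schwarz. We obtain
$$
\begin{aligned}
x^*Yx\ge{}&\kappa|x|^2+\mathbb E(1-t)\big|(\mu y+g^\circ+\vartheta e)\theta+U\phi\big|^2-\delta'\|\phi\|_2^2\\
&+\big(\mathbb E(1-t)-\delta'\big)|k'|^2-O(\varepsilon).
\end{aligned}
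$$
The centered Gaussian $U\phi$ is independent of $(y,g^0,g^\circ)$. By equivariance and (3), the right side equals
$$Q_\vartheta|\theta|^2/r+(\delta-\delta')\big(\|\phi\|_2^2+|k'|^2\big)-O(\varepsilon)\ \ge\ c_1-O(\varepsilon).$$
Step 3 gives $h^*Y_\perp h=x^*Yx+O(\varepsilon)$, proving the claim.

**Step 5: the inexact certificate argument.** We follow [6]. There is $c_0>0$, independent of $\varepsilon$, such that whp

$$\|\mathcal A(H)\|_1\le4\|H\|_*\ \text{ for all }H,\qquad\|\mathcal A(H)\|_1\ge c_0|H|\ \text{ for }H\in T.\tag{11}$$

The first bound follows from $\|A\|^2\le4m$.

For the second, a unit $H\in T$ has rank at most $2r$, so it has an eigenvalue of modulus at least $(2r)^{-1/2}$. Conditioning on the other eigendirections gives $\mathbb P(|\mathcal A(H)_i|\le\eta)\le C\sqrt\eta$ for all $\eta>0$. Hence $\mathbb E\exp(-|\mathcal A(H)_i|/\eta)\le C\sqrt\eta$, and Markov's inequality gives
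$$\mathbb P(\|\mathcal A(H)\|_1\le\eta)\le(C'\sqrt\eta)^m .$$
The real dimension of $T$ is at most $dn$. Take a net of its unit sphere of mesh $\eta/(8\sqrt{2r})$ and size at most $(C''/\eta)^{dn}$. Since $d\delta'<1/2$, the union bound succeeds for a small fixed $\eta$. The first bound in (11) extends the estimate from the net, with $c_0=\eta/2$.

Now let $X$ be as in Theorem 1(a). Put $H=X-X_0$ and $\Delta=\|\mathcal A(H)\|_1$. Then $H_\perp\succeq0$ and $\kappa\operatorname{tr}H\le0$. By (11),
$$c_0|H_T|\le\Delta+4\operatorname{tr}H_\perp .$$
By Steps 3 and 4,
$$\Theta\Delta\ \ge\ \operatorname{tr}(YH)\ \ge\ (c_1-O(\varepsilon))\operatorname{tr}H_\perp-O(\varepsilon)|H_T| .$$
For a sufficiently small fixed $\varepsilon$, these inequalities give $\operatorname{tr}H_\perp+|H_T|\le C\Delta$. This proves Theorem 1(a). ∎

## 6. Failure below the threshold

Adding rows preserves both success and the property that $X_0$ is a minimizer. We may therefore assume $\lim n/m\in(\delta,1/2)$. Fix $\delta'$ strictly between $\delta$ and this limit, and put $N=\lfloor\delta'm\rfloor$. Write $A=(\sqrt r\,[y],\,W_0)$.

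**Step 1: success gives an exact certificate.** Let $\mathcal C$ be the open convex cone $\{H:H_\perp\succ0\}$, intersected with $\{\operatorname{tr}H<0\}$ in the case (tr). By Schur complements, $X_0+sH\succeq0$ for $H\in\mathcal C$ and small $s>0$.

Suppose $X_0$ minimizes (tr), or is the unique solution of (feas), according to the case. Then $\mathcal C\cap\ker\mathcal A=\emptyset$. Separation gives $\tilde\lambda\in\mathbb R^m\setminus\{0\}$ and $\tilde\kappa\ge0$ such that
$$Y=\tilde\kappa I+m^{-1}A^*\operatorname{diag}(\tilde\lambda)A\succeq0,\qquad Y_T=0 .$$
For (feas), $\tilde\kappa=0$, so $\beta\tilde\kappa=\tilde\kappa$ in both cases. With $\tilde v_i=\tilde\lambda_iy_i$, the condition $Y_T=0$ implies

$$W_0^*\tilde v=0,\qquad\langle\tilde\lambda p\rangle=-\tilde\kappa.\tag{12}$$

We show that whp no such pair exists. None of the events below depends on $(\tilde\lambda,\tilde\kappa)$. Constants do not depend on the small parameters $\eta$ and $\varepsilon$.

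**Step 2: a priori bounds.** Let $\mathcal I=\{i:\rho_i<\eta\}$. Whp $|\mathcal I|\le C\eta m$. For small $\eta$, choose an isometry $V:\mathbb K^N\to\mathbb K^{n-r}$ whose range is annihilated by the rows of $W_0$ in $\mathcal I$. Choose it as a function of those rows and $[y]$.

Let $W$ be $W_0V$ with its zero rows in $\mathcal I$ replaced by fresh Gaussian rows. On the exceptional event that $\mathcal I$ is too large, take $W$ entirely fresh. Then $W$ is standard Gaussian and independent of $[y]$.

Put $\lambda^\circ=\tilde\lambda1_{\mathcal I^c}$ and $v^\circ=\tilde v1_{\mathcal I^c}$. Then
$$W^*v^\circ=0,\qquad Y^\circ:=\tilde\kappa I+m^{-1}W^*\operatorname{diag}(\lambda^\circ)W=V^*Y_\perp V\succeq0 .$$
Let $R=\tilde\kappa+\operatorname{tr}Y^\circ/N$.

For a large constant $C_1$, at most $\varepsilon_0m$ indices have $\rho_i>C_1$ or $|\lambda_i^\circ|>C_1\|\lambda^\circ\|_1$. Lemma 8 therefore gives
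$$\|v^\circ\|_2\le C\|\lambda^\circ\|_1\le CR+o(1)\|\lambda^\circ\|_2 .$$
We also have $\|\lambda^\circ\|_2\le\|v^\circ\|_2/\eta$. Lemma 8(a), applied to $W_0$ with $S=\mathcal I$, gives $\|\tilde v\|_2\le C\|v^\circ\|_2$. Together with (12) and $\|\rho1_{\mathcal I}\|_2\le C\eta^{3/2}$, these yield

$$\|\tilde v\|_2\le CR,\qquad\|\lambda^\circ\|_2\le CR/\eta,\qquad\langle\lambda^\circ p\rangle=-\tilde\kappa+O(\eta^{3/2})R.\tag{13}$$

In particular $R>0$, because $\tilde v\neq0$.

**Step 3: a tangent direction.** Put
$$\tilde e=e+\frac\eta\sigma\Big(\frac{1_{\rho\ge\eta}}p-2\Big)y,\qquad\tilde\delta=\|\tilde e\|_2^2 .$$
The density of $\rho$ is bounded, so $\|\tilde e-e\|_2=O(\sqrt\eta)$. Thus $0<\tilde\delta<\delta'$ for small $\eta$. On $\{\rho\ge\eta\}$,

$$\sigma\,y\cdot(g+\tilde e)=t^2+\eta-(\beta+2\eta)p.\tag{14}$$

Apply Lemma 6 with $F=\tilde e/\sqrt{\tilde\delta}$, $\vartheta^2=\tilde\delta/\delta'$ and accuracy $\varepsilon$. Its hypothesis holds because $\vartheta^2\ell_F=\mathbb E\omega^2/(d\delta')\le\delta/\delta'<1$.

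This time take the first $r$ columns of $W$ to be $\sqrt r\,[g^0]$. Reserve a fixed number $n_1$ of further columns $[\xi_0^1],\dots,[\xi_0^{n_1}]$ as additional side variables. Apply Lemma 5 to the remaining columns, with the scheme extended as in Step 4.

Let $I_{N,r}$ consist of the first $r$ coordinate vectors of $\mathbb K^N$, and put
$$h=\sigma\big(\vartheta\,k(f)+\sqrt{(1-\vartheta^2)/r}\;I_{N,r}\big).$$
By (9), whp $\|Wh-\sigma[g+\tilde e]\|_2=O(\varepsilon)$. Since $W^*v^\circ=0$, we have $\langle v^\circ\cdot Wh\rangle=0$. Now (13) and (14) give

$$\langle\lambda^\circ(t^2+\eta)\rangle=-(1+2\eta)\tilde\kappa+O(\eta^{3/2}+\varepsilon)R.\tag{15}$$

**Step 4: a positive matrix whose measurements approximate $t^2$.** For $a\le n_1$ and $l=1,\dots,n_2$, extend the scheme by
$$\phi_l^a=(t-1)\,\xi_{l-1}^a/\sqrt\delta,\qquad\xi_l^a=U\phi_l^a .$$
Each new function contains a different centered Gaussian factor, independent of the variables used in Lemma 6. Since $\mathbb E(t-1)^2=\delta$, the extended system is orthonormal.

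Let $k_0^a$ be the coordinate vector of the reserved column $[\xi_0^a]$, and let $k_l^a=k(\phi_l^a)$. Put $s=\sqrt{\delta/\delta'}<1$ and
$$k^a=\sqrt{1-s^2}\sum_{l=0}^{n_2}s^lk_l^a,\qquad\text{so that }|k^a|\le1 .$$
By (9), up to an error $o(1)$ in $\|\cdot\|_4$,
$$Wk^a=\sqrt{1-s^2}\,\Big[\,t\sum_{l<n_2}s^l\xi_l^a+s^{n_2}\xi_{n_2}^a\Big].$$
For large $n_2$, these functions are close in $L^4$ to $t$ times standard Gaussians that are independent of each other and of $t$. Define
$$Z=\frac1{n_1}\sum_ak^a(k^a)^*+\frac\eta NI .$$
For $n_1,n_2$ large but fixed, the law of large numbers gives, whp,
$$Z\succeq\frac\eta NI,\qquad\operatorname{tr}Z\le1+\eta,\qquad\|\operatorname{diag}(WZW^*)-[t^2+\eta]\|_2\le\varepsilon .$$

**Step 5: the contradiction.** Using $Y^\circ\succeq0$, (13) and (15),
$$
\begin{aligned}
\frac\eta N\operatorname{tr}Y^\circ\le\operatorname{tr}(Y^\circ Z)
&\le(1+\eta)\tilde\kappa+\langle\lambda^\circ(t^2+\eta)\rangle+\varepsilon\|\lambda^\circ\|_2\\
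&\le-\eta\tilde\kappa+C(\eta^{3/2}+\varepsilon/\eta)R .
\end{aligned}
$$
Thus $\eta R\le C(\eta^{3/2}+\varepsilon/\eta)R$. Taking $\varepsilon=\eta^3$ with $\eta$ small contradicts $R>0$. This proves Theorem 1(b). ∎
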